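# Smoothness of flat solutions of filtration equations and classical solvability of the degenerate two-phase Stefan problem for large times

Claude

*Autonomous unpublished manuscript*

We prove that flatness implies smoothness for the equation $e_t=\Delta\phi(e)$ with an arbitrary nondecreasing Hölder continuous function $\phi$. If $\phi(e)$ is close in $L^1$ to a solution with smooth nondegenerate level sets, then its own level sets are $C^\infty$ in space and time, with estimates uniform in $\phi$. We deduce that, for steady or slowly varying nondegenerate boundary data, every weak solution of the multidimensional two-phase Stefan problem of porous medium type is classical after a time that does not depend on the initial data. An example shows that for degenerate boundary data a smooth initial interface can become singular and stay singular forever.

**Key words:** free boundary, Stefan problem, filtration equation, porous medium equation, classical solvability, eventual regularity.

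## 1. Statement of the problem and the main results

The two-phase Stefan problem with power-law conductivity in $\mathbb R^N$, $N\ge2$, is
$$
u_t=\operatorname{div}(a^\pm|u|^{m-1}\nabla u)\ \text{ in }\{\pm u>0\},\qquad k\mathcal V=|\nabla v^+|-|\nabla v^-|\ \text{ on }\{u=0\}. \tag{1.1}
$$
Here $m,a^\pm>0$, the latent heat is $k\ge0$, $v^\pm=\frac{a^\pm}{m}|u|^{m-1}u$ in the two phases, and $\mathcal V$ is the velocity of the interface towards the negative phase. The weak form of (1.1) is the filtration equation
$$
e_t=\Delta v,\qquad v=\phi(e), \tag{1.2}
$$
for the enthalpy $e$, with
$$
\phi(s)=\tfrac{a^+}{m}(s-k)_+^m-\tfrac{a^-}{m}(-s)_+^m. \tag{1.3}
$$

For smooth nondegenerate data, (1.1) has a classical solution for a short time. This is due to Meirmanov [19] and Hanzawa [16] for $m=1$, and to Degtyarev [9] for $m>1$. Weak solutions exist for all time. The function $v$ is continuous for $m=1$ [5], and more generally for Lipschitz $\phi$ [12].

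For $m=1$ there are global classical solutions near equilibrium [19, 15]. Athanasopoulos, Caffarelli and Salsa [2] proved regularity of flat free boundaries; see also [8], the one-phase theory in [10], and the linearized two-phase theory in [13]. These works use uniform parabolicity in each phase. Eventual smoothness for large data is known in one-phase situations, such as the exterior Stefan problem [22] and the porous medium equation [17]. For general two-phase data with $m=1$, the recent paper [21] bounds the displacement of the interface. We know of no earlier result showing that a weak solution of the degenerate multidimensional problem (1.1) becomes classical, and of no flatness theorem for (1.2) with general $\phi$. Our aim is to prove both.

Let $\phi$ be continuous and nondecreasing. A *weak solution* in an open set $\mathcal O\subset\mathbb R^{N+1}$ is a bounded function $e$ such that $\nabla v\in L^2_{\rm loc}$ and (1.2) holds in distributions. Mushy regions are allowed. Our only structural assumption is that, for some $\gamma\in(0,1]$,
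$$
|e|\le M,\qquad \|\phi\|_{C^{0,\gamma}[-M,M]}\le M. \tag{1.4}
$$
Thus $\phi$ may have infinitely many flat pieces, and it may be a Cantor function.

Write $x=(x',x_N)$ and $z=(x',t)\in\mathbb R^N$. The symbols $\nabla'$ and $\Delta'$ refer to $x'$. A *graph function* on an open box $P\subset\mathbb R^N\times\mathbb R$ is a Lipschitz function $\Phi(z,y)$ with $\inf\Phi_y>0$, such that all $z$-derivatives of $\Phi$ and $\Phi_y$ are bounded. It *represents* $v$ if
$$
v(x',\Phi(z,y),t)=y\qquad\text{for a.e. }(z,y)\in P .
$$
A point is *regular* if, after a rotation of $x$, it has the form $(x',\Phi(z,y),t)$ for such a $\Phi$. Near a regular point, $v$ is Lipschitz and each of its level sets is a $C^\infty$ hypersurface in space-time.

**Theorem 1.1.** *Let $e_i$ and $e$ be weak solutions in $\mathcal O$, with nonlinearities $\phi_i$ and $\phi$, satisfying (1.4) with the same $M$ and $\gamma$. Let $\phi_i\to\phi$ uniformly on $[-M,M]$ and $v_i\to v$ in $L^1_{\rm loc}$. Suppose that a graph function $\Phi$ on a box $P$ represents $v$.*

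*Then every point of $P$ lies in a box on which, for all large $i$, a graph function $\Phi_i$ represents $v_i$. The functions $1/\partial_y\Phi_i$ and each $z$-derivative of $\partial_y\Phi_i$ are bounded uniformly in $i$. Moreover, $\Phi_i\to\Phi$ uniformly together with all $z$-derivatives.*

The function $x_N$ is a stationary solution whatever $\phi$ is. By the Arzelà–Ascoli theorem we therefore obtain the following statement.

*There is $\varepsilon=\varepsilon(N,\gamma,M)>0$ such that, if a weak solution in $(-1,1)^{N+1}$ satisfies (1.4) and $\|v-x_N\|_{L^1}\le\varepsilon$, then all points of $(-\frac12,\frac12)^{N+1}$ are regular.*

Theorem 1.1 also gives $C^\infty$ convergence of the level sets, near regular points of the limit, when the enthalpy is smoothed or the latent heat tends to zero. It requires a nonzero gradient on both sides of each level, so it does not treat one-phase fronts.

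We turn to the Dirichlet problem. Let $\Omega$ be a bounded smooth domain, and let $V\in C^1(\overline\Omega\times[0,\infty))$ be the harmonic extension in $x$ of the boundary data. We consider weak solutions in $\Omega\times(0,\infty)$ with $v-V\in L^2(0,T;H^1_0(\Omega))$ for all $T$. We assume that
$$
|V|+|\nabla V|\le M\ \text{ in }\Omega,\qquad |V|\ge\nu>0\ \text{ on }\partial\Omega, \tag{1.5}
$$
$$
|V|+|\nabla V|\ge\nu\ \text{ in }\Omega. \tag{1.6}
$$
By Sard's theorem, steady data satisfying (1.5) generically satisfy (1.6) for some $\nu$.

We call a solution *classical* on a time interval if the following hold there. The function $v$ is continuous, and $\{v=0\}$ is a $C^\infty$ hypersurface in space-time that does not reach $\partial\Omega$. Off this hypersurface $v$ is smooth. Up to it, $v$ is $C^1$ from each side with $\nabla v^\pm\ne0$. Finally, (1.1) holds pointwise.

**Theorem 1.2.** *Let $\phi$ be given by (1.3), and let (1.5) and (1.6) hold. There are $\varepsilon_*,T_*>0$ such that, if $|V_t|\le\varepsilon_*$, then every weak solution is classical for $t>T_*$. For $m>1$ these constants depend only on $\Omega,m,k,a^\pm,M,\nu$. For $m\le1$ they depend also on a bound for $|e|$.*

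*If $V$ does not depend on $t$, the interface converges to $\{V=0\}$ in $C^\infty$ as $t\to\infty$. If $N=2$, $\Omega$ is doubly connected, and $V$ has opposite signs on the two boundary curves, then (1.6) can be omitted.*

The last situation is the planar case of the geometry in [9].

In the one-phase melting problem in $\mathbb R^3$ the interface is smooth at almost every time, by a theorem of Figalli, Ros-Oton and Serra [14]. With two phases this fails, even for polynomial data.

**Theorem 1.3.** *Let $\phi$ be given by (1.3) with $m\ge1$ and $a^+=a^-$. Let $\Omega$ be the unit ball, and let the initial and boundary values of $v$ be those of*
$$
v_0=x_N\Big(\frac12-\frac{N+2}{3}x_N^2\Big).
$$
*The initial interface consists of three parallel flat discs, on which $\nabla v_0\ne0$. Nevertheless, for every large $t$, each open radius of the disc $\Omega\cap\{x_N=0\}$ contains a point near which $\{v(\cdot,t)=0\}$ is not a topological hypersurface.*

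Our last result needs neither flatness nor boundary conditions.

**Theorem 1.4.** *Let $\phi$ be Lipschitz and nondecreasing. There is a null set $\mathcal N\subset\mathbb R$, depending only on $\phi$, with the following property. Let $e$ be a weak solution with continuous $v$, and let $v(x_0,t_0)\notin\mathcal N$. Then either $(x_0,t_0)$ is regular, or*
$$
\sup_{|x-x_0|\le r,\ |t-t_0|\le r^2}|v-v(x_0,t_0)|=O(r^\theta)\qquad\text{for every }\theta<2 .
$$
*In particular, $\nabla v=0$ almost everywhere outside the open set of regular points.*

The proof of Theorem 1.1 uses no Harnack inequality and no Schauder theory. We rearrange $v$ monotonically on vertical lines, and we smooth the result at higher and higher frequencies, as in Nash's iteration [20]. An exact energy identity shows that the distance from $v$ to these smooth approximations decays faster than any power. We use the kinetic function $\mathbf 1_{\{e>s\}}$ as in [7]. The idea of measuring an excess from smooth solutions, so as to reach $C^\infty$ directly, appears for varifolds in [3].

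Section 2 contains two standard lemmas. In Section 3 we take $v$ as an independent variable. Section 4 gives the linearized identities and the energy estimate, and Section 5 gives one step of the iteration. Theorem 1.1 is proved in Section 6, and the other theorems in Section 7.

## 2. Auxiliary results on weak solutions

We often use the following property of Sobolev functions:
$$
\nabla v=0\ \text{ a.e. on }v^{-1}(E)\quad\text{whenever }E\subset\mathbb R\text{ is a null set.} \tag{2.1}
$$
The next lemma is the chain rule of [1, 6].

**Lemma 2.1.** *Let $\zeta(x,t,y)$ be Lipschitz, with $\zeta_t$ continuous, and let it vanish for $(x,t)$ outside a compact subset of $\mathcal O$. Then, for any constant $s_0$,*
$$
\iint\int_{s_0}^{e}\zeta_t(x,t,\phi(s))\,ds\,dx\,dt=\iint\nabla v\cdot\nabla\big(\zeta(x,t,v)\big)\,dx\,dt. \tag{2.2}
$$
*For the Dirichlet problem, compact support in $x$ is not needed if $\zeta$ is nondecreasing in $y$ and $\zeta(\cdot,t,v)\in H_0^1(\Omega)$ for a.e. $t$.*

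**Proof.** If $\zeta$ is nondecreasing in $y$, then
$$
\int_{e(t)}^{e(t+\tau)}\zeta(x,t,\phi(s))\,ds\ \ge\ \zeta(x,t,v(t))\big(e(t+\tau)-e(t)\big)=\zeta(x,t,v(t))\,\Delta\!\int_t^{t+\tau}v .
$$
Integrate in $(x,t)$, move the time shift onto $\zeta$ on the left, and divide by $\tau$. The limits $\tau\to+0$ and $\tau\to-0$ give the two inequalities that make up (2.2). In general, add $C\eta(x,t)y$ to $\zeta$, where $\eta$ is a cutoff function, and use linearity. ∎

The choice $\zeta=\eta^2y$ bounds $\nabla v$ in $L^2_{\rm loc}$ in terms of $M$. Below, $K_\sigma$ denotes concentric cubes in $\mathbb R^{N+1}$ of half-side $\sigma\le1$.

**Lemma 2.2.** *Assume (1.4). There are $B=B(N,\gamma)$ and $c=c(N,\gamma,M)>0$ such that, if $K_{2\sigma}\subset\mathcal O$ and*
$$
|\{v>y\}\cap K_{2\sigma}|\le c\,\sigma^B,
$$
*then $v\le y+\sigma$ a.e. in $K_\sigma$. For the Dirichlet problem the cube may meet the lateral boundary, provided that $V\le y$ there. The symmetric lower bound also holds.*

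**Proof.** This is De Giorgi's iteration. We may assume that $y\ge\phi(-M)$. Put $y_j=y+\sigma(1-2^{-j})$, and let $\mu_j$ be the measure of $\{v>y_j\}\cap K_{\sigma(1+2^{-j})}$. Let $\eta_j$ cut off between this cube and the next one. Put $f_j=\eta_j(v-y_j)_+$ and $p=1+1/\gamma$.

By (1.4), $\int_{-M}^e(\phi(s)-y_j)_+\,ds\ge c(v-y_j)_+^p$. Testing in Lemma 2.1 with $\eta_j^2(v-y_j)_+$, times a cutoff in $t$, therefore gives
$$
\sup_t\int f_j^p\,dx+\iint|\nabla f_j|^2\le C4^j\sigma^{-2}\mu_j .
$$
By the parabolic Sobolev inequality [11, Ch. I],
$$
\iint f_j^{2+2p/N}\le C\Big(\sup_t\int f_j^p\,dx\Big)^{2/N}\iint|\nabla f_j|^2 .
$$
Hence $\mu_{j+1}\le C(2^j/\sigma)^{B'}\mu_j^{1+2/N}$ with $B'=B'(N,\gamma)$. For suitable $B$ and $c$ this forces $\mu_j\to0$. ∎

In particular, if solutions satisfy (1.4) uniformly and $v_i$ converges in $L^1_{\rm loc}$ to a continuous function, then the convergence is locally uniform.

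## 3. Reduction to a problem in a fixed domain

Fix $R,L\in(0,1]$. Put $I_r=(-r,r)$, $D_r=I_r^N$ and $P_r=D_r\times I_r$. In Sections 3–5, $e$ is a weak solution for $(z,x_N)\in D_{2R}\times(-2L,2L)$ that satisfies (1.4) and
$$
\pm v>R\qquad\text{for }\pm x_N>L/2 . \tag{3.1}
$$
For $R/2\le r\le R$ put
$$
J_r=\phi^{-1}(I_r)\subset[-M,M],\qquad W_r=\{(z,x_N):z\in D_r,\ |v|<r\},\qquad \beta(y)=\max\phi^{-1}(y).
$$

We use the following conventions. A function of $y$ is regarded as a function of $s$ through $y=\phi(s)$. A function of $s$ is regarded as a function of $y$ through $s=\beta(y)$. On $W_r$, such functions are evaluated at $y=v$ and $s=e$. By (2.1), $e=\beta(v)$ a.e. on $\{\nabla v\ne0\}$. Suprema are essential in $z$, but are taken over all $y$ and $s$.

### 3.1. The rearrangement

For a.e. $z$, the function $v(z,\cdot)$ is absolutely continuous. Let $U_-(z,y)$ and $U_+(z,y)$ be the lowest and the highest point at which it equals $y$. Define
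$$
\widetilde U(z,s)=-L+\big|\{x_N\in(-L,L):e(z,x_N)\le s\}\big|,\qquad U(z,y)=\widetilde U(z,\beta(y)).
$$
Both functions lie between $U_-$ and $U_+$.

For $F\in L^1(W_r)$, let $[F]$ be the measure on $P_r$ defined by
$$
\int\zeta\,d[F]=\int_{W_r}\zeta(z,v)\,F\,dx_N\,dz .
$$

Let $f$ be a bounded Borel function that vanishes outside $I_r$, and put $Z(y)=\int_{-\infty}^yf$. Then $\int_{-L}^LZ(v)\,dx_N=\int f\,(L-U)\,dy$. Writing $v_N=\partial v/\partial x_N$ and integrating by parts, we get
$$
\int f(v)v_N\,dx_N=\int f\,dy,\qquad \int x_Nf(v)v_N\,dx_N=\int fU\,dy. \tag{3.2}
$$
Letting $f$ depend on $z$ and integrating by parts in $x'$ as well, we get
$$
[v_N]=1,\qquad[\nabla'v]=-\nabla'U. \tag{3.3}
$$

Suppose that $\zeta(z,x_N,y)$ has the regularity required in Lemma 2.1, and vanishes for $(z,y)$ outside a compact subset of $P_r$. By (3.1), the strips $|x_N|>L/2$ contribute nothing to either side of (2.2). A cutoff in $x_N$ can therefore be removed, and
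$$
\int_{D_r}\int_{J_r}\int_{-L}^L\mathbf 1_{\{e>s\}}\,\zeta_t\,dx_N\,ds\,dz=\int_{W_r}\nabla v\cdot\nabla\big(\zeta(z,x_N,v)\big). \tag{3.4}
$$
For $\zeta=\zeta(z,y)$ this reads
$$
-\iint\zeta_t\,\widetilde U\,ds\,dz=\int_{W_r}\big(\nabla'\zeta\cdot\nabla'v+\zeta_y|\nabla v|^2\big). \tag{3.5}
$$

Fix $\vartheta\in C_c^\infty(I_{R/2})$ with $\int\vartheta=1$. For a function $f(z,s)$ put
$$
(\mathcal Lf)(z,s)=\int\vartheta(y)\Big(\Delta'\int_{\beta(y)}^sf(z,\tau)\,d\phi(\tau)-\partial_t\int_{\beta(y)}^sf(z,\tau)\,d\tau\Big)dy .
$$
Regarded as a function of $y$, $\mathcal Lf$ has zero mean against $\vartheta$, by antisymmetry. It follows that
$$
[\,|\nabla v|^2\,]=\int\vartheta(v)|\nabla v|^2\,dx_N+\mathcal L\widetilde U . \tag{3.6}
$$
Indeed, the two sides have the same mean, and by (3.3) and (3.5) they have the same $y$-derivative.

For each $y$, the right sides of (3.3) and (3.6) are distributions in $z$ of order at most two, with bounds uniform in $y$. By mollification in $y$ and (2.1), these identities may be tested with functions that are smooth in $z$, with bounded $z$-derivatives, and only Borel in $y$.

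### 3.2. Approximate solutions

Fix $\Lambda\ge1$. Let $\Phi$ be a graph function on $P_r$, with a Borel version of $\Phi_y$ that is smooth in $z$ for every $y$. Let $q$ be a function on $D_r\times J_r$ with bounded $z$-derivatives of all orders. We call the pair $(\Phi,q)$ *admissible* if $q-\mathcal L\Phi$ does not depend on $s$, that is,
$$
d_sq=\Delta'\Phi\,d\phi(s)-\Phi_t\,ds, \tag{3.7}
$$
and if
$$
|\Phi|\le L,\qquad\Phi_y,\,q\ge1/\Lambda,\qquad|\partial_z^\alpha(\Phi,\Phi_y,q)|\le\Lambda\quad\text{for }|\alpha|\le3. \tag{3.8}
$$
Its *defect* is
$$
g(z,y)=q\,\Phi_y-1-|\nabla'\Phi|^2 .
$$

Thus the linear conservation law holds exactly, and the constitutive law holds up to $g$. Regular solutions have no defect.

**Lemma 3.1.** *Suppose that $U_-=U_+=\Phi$ on $P_r$, where $\Phi$ is a graph function. Then there is $q$ such that $(\Phi,q)$ is admissible for some $\Lambda$, and $g=0$ for a.e. $y$.*

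**Proof.** A change of variables gives $[|\nabla v|^2]=(1+|\nabla'\Phi|^2)/\Phi_y$. Let $q(z,s)$ be the right side of (3.6). Then (3.7) holds and $g=0$ for a.e. $y$. The function $q$ is continuous in $s$, and it is affine in $s$ on each interval where $\phi$ is constant. So the lower bound for $q$ at $s=\beta(y)$, valid for a.e. $y$, extends to all $s$. ∎

## 4. The linearization of the problem and the energy estimate

Let $(\Phi,q)$ be admissible on $P_r$. Constants $C$ and $c$ depend only on $N,\gamma,M,R,L,\Lambda$. Put
$$
H=U-\Phi,\qquad\widetilde H=\widetilde U-\Phi,\qquad\rho=\max_\pm|U_\pm-\Phi|,\qquad n=(-\nabla'\Phi,1),\qquad Q=|n|^2/\Phi_y .
$$
On $W_r$ define the height $h=\Phi(z,v)-x_N$. Then
$$
\nabla h=\Phi_y\nabla v-n,\qquad |h|,\ |H|,\ |\widetilde H|\le\rho .
$$
Define also
$$
F_1=\nabla'v+v_N\nabla'\Phi,\qquad F_2=|\nabla v|^2-qv_N,\qquad F_3=-h_N-|\nabla h|^2/|n|^2 .
$$
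All three vanish where $\nabla v=0$. Substituting $\nabla v=(n+\nabla h)/\Phi_y$ gives
$$
\Phi_yF_1=\nabla'h+h_N\nabla'\Phi,\qquad\Phi_y^2F_2=2n\cdot\nabla h+|\nabla h|^2-|n|^2h_N-g(1+h_N). \tag{4.1}
$$
Hence $|F_1|\le C|\nabla h|$ and $|F_2|+|F_3|\le C(|\nabla h|+|g|+|\nabla h|^2)$.

**Lemma 4.1.** *Put $w(z)=\int\vartheta(v)F_2\,dx_N$. For $\zeta\in C_c^\infty(P_r)$ and $s_1<s_2$ in $J_r$ we have*
$$
[F_1]=-\nabla'H,\qquad[F_2]=w+\mathcal L\widetilde H, \tag{4.2}
$$
$$
-\iint\zeta_t\widetilde H\,ds\,dz=\int_{W_r}(\nabla'\zeta\cdot F_1+\zeta_yF_2), \tag{4.3}
$$
$$
\widetilde H(z,s_2)-\widetilde H(z,s_1)=-\int_{\{s_1<e\le s_2\}}h_N\,dx_N, \tag{4.4}
$$
$$
2\nabla'\Phi\cdot[F_1]+\Phi_y[F_2]+Q[F_3]+g=0. \tag{4.5}
$$

**Proof.** To get (4.2) and (4.3), subtract from (3.3), (3.6) and (3.5) the corresponding relations for $(\Phi,q)$, using (3.7). Formula (4.4) follows from $h_N=\Phi_yv_N-1$ and (3.2). By (4.1),
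$$
2\nabla'\Phi\cdot F_1+\Phi_yF_2+QF_3+gv_N=0
$$
pointwise, and this gives (4.5). ∎

For a large constant $\Lambda_1=\Lambda_1(N,\Lambda)$ put
$$
\Sigma=\{v_N<1/\Lambda_1\}\cup\{|\nabla v|>\Lambda_1\},\qquad \mathcal B_r=\int_{W_r\cap\Sigma}(1+|\nabla v|^2).
$$
The quantity $\mathcal B_r$ does not depend on the pair. On $W_r\cap\Sigma$ we have $|\nabla h|\ge\frac12$, so that
$$
1+|\nabla v|^2\le C|\nabla h|^2\ \text{ on }W_r\cap\Sigma,\qquad \mathcal B_r\le C\int_{W_r}|\nabla h|^2. \tag{4.6}
$$
Moreover, $1\le\Lambda_1v_N+C(1+|\nabla v|^2)\mathbf 1_\Sigma$. By (3.2), every Borel function $f\ge0$ on $P_r$ therefore satisfies
$$
\int_{W_r}f(z,v)\le C\int_{P_r}f+C\,\mathcal B_r\sup f. \tag{4.7}
$$
The same inequality holds on almost every vertical line.

**Lemma 4.2.** *For $0<\delta\le R/4$,*
$$
\int_{W_{r-\delta}}|\nabla h|^2\le\frac C{\delta^2}\Big(\sup_{y\in I_r}\int_{D_r}\rho^2\,dz+\int_{P_r}g^2+\mathcal B_r\sup_{P_r}(\rho+|g|)\Big). \tag{4.8}
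$$

**Proof.** Let $\omega\in C_c^\infty(P_r)$. We use (3.4) with $\zeta=\omega\,(\Phi-x_N)$.

If $\mathbf 1_{\{e>s\}}$ is replaced by $\mathbf 1_{\{x_N>\Phi\}}$, the left side of (3.4) becomes the integral of $\partial_t\int_\Phi^L\zeta\,dx_N$, which is zero. Subtracting this, we find that the left side equals
$$
\iint\big(\omega_t\,\mathcal E-\omega\,\Phi_t\widetilde H\big)\,ds\,dz,\qquad \mathcal E=\int_{-L}^L\big(\mathbf 1_{\{e>s\}}-\mathbf 1_{\{x_N>\Phi\}}\big)(\Phi-x_N)\,dx_N .
$$
The two indicators agree for $|x_N-\Phi|>\rho$, so $0\le\mathcal E\le\rho^2$.

For fixed $z$, the function $q$ is continuous and of bounded variation in $s$, and $d_s\widetilde U$ is the image of $dx_N$ under $e$. By (3.7), Stieltjes integration by parts, and (3.2),
$$
-\int\omega\Phi_t\widetilde H\,ds=\int\omega\widetilde H\,d_sq-\int\omega H\Delta'\Phi\,dy=\int\omega\,q\,h_N\,dx_N-\int H(\omega_yq+\omega\Delta'\Phi)\,dy .
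$$
Put $f=\nabla'\omega\cdot\nabla'\Phi-\omega_yq$, so that $\omega_yq+\omega\Delta'\Phi=\operatorname{div}'(\omega\nabla'\Phi)-f$. By (4.2) and (3.2),
$$
\int_{P_r}H\operatorname{div}'(\omega\nabla'\Phi)=\int_{W_r}\omega\,\nabla'\Phi\cdot F_1,\qquad\int_{P_r}Hf=-\int_{W_r}hfv_N .
$$
The right side of (3.4) is
$$
\int_{W_r}\Big(\omega\,\nabla v\cdot\nabla h+h\big(\nabla'\omega\cdot\nabla'v+\omega_y|\nabla v|^2\big)\Big).
$$
Collecting terms gives the exact identity
$$
\int_{W_r}\omega\,\mathcal D=\iint\omega_t\,\mathcal E\,ds\,dz-\int_{W_r}h\,(\nabla'\omega\cdot F_1+\omega_yF_2), \tag{4.9}
$$
where $\mathcal D=\nabla v\cdot\nabla h-qh_N+\nabla'\Phi\cdot F_1$.

On $\{\nabla v\neq0\}$ we have $q\Phi_y=|n|^2+g$ a.e., and (4.1) gives $\mathcal D=(|\nabla h|^2-gh_N)/\Phi_y$. On $\{\nabla v=0\}$ we have $\nabla h=-n$ and $\mathcal D=q\ge1/\Lambda$. In both cases,
$$
\mathcal D\ge c|\nabla h|^2-Cg^2 .
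$$
Since $\nabla h$ is bounded off $\Sigma$, we also have
$$
|F_1|+|F_2|\le C(|\nabla h|+|g|)+C(1+|\nabla v|^2)\mathbf 1_\Sigma .
$$
Take $\omega=\chi^2$, where $\chi=1$ on $P_{r-\delta}$ and the first derivatives of $\chi$ are bounded by $C/\delta$. Young's inequality gives
$$
\int_{W_r}\chi^2|\nabla h|^2\le\frac C{\delta^2}\Big(\sup_y\int_{D_r}\rho^2\,dz+\int_{W_r}(h^2+g^2)+\mathcal B_r\sup\rho\Big).
$$
It remains to apply (4.7) to $\rho^2+g^2$. ∎

## 5. The improvement of an approximate solution

We measure the quality of an admissible pair on $P_r$ by
$$
\varepsilon^2=\sup_{y\in I_r}\int_{D_r}\rho^2\,dz+\int_{P_r}g^2+\int_{W_r}|\nabla h|^2,\qquad G=\sup_{P_r}|g| .
$$

Fix an admissible pair $(\Phi_0,q_0)$ on $P_R$. The symbol $O(\delta^\infty)$ denotes a quantity bounded by $C_p\delta^p$ for every $p$. The constants $C_p$ may depend also on bounds for all $z$-derivatives of $\Phi_0$, $\partial_y\Phi_0$ and $q_0$.

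To a small $\delta>0$ we associate the frequency
$$
\lambda=\delta^{-16-4/\gamma}.
$$
We fix $A=A(N,\gamma)\ge2B+5$ such that $\delta^A\le\lambda^{-N-3}$. The word *spectrum* refers to the Fourier transform in $z$.

**Lemma 5.1.** *Let $\delta$ be small, and let $(\Phi,q)$ be admissible on $P_r$, where $r-4\delta\ge R/2$. Suppose that $\Phi-\Phi_0$, $\Phi_y-\partial_y\Phi_0$ and $q-q_0$ extend to all $z\in\mathbb R^N$, are bounded by $1$, and have spectrum in $\{|\xi|\le\lambda/4\}$. Suppose also that*
$$
\varepsilon\le\delta^{2A},\qquad G\le\delta^A. \tag{5.1}
$$
*Then there are functions $\Psi$ on $\mathbb R^N\times I_r$ and $\psi$ on $\mathbb R^N\times J_r$ that satisfy (3.7) and have spectrum in $\{|\xi|\le2\lambda\}$, with*
$$
|\Psi|+|\Psi_y|+|\psi|\le C(G+\lambda^{N+2}\varepsilon). \tag{5.2}
$$
*If the pair $(\Phi+\Psi,q+\psi)$ satisfies (3.8), then its quantities on $P_{r-4\delta}$ satisfy*
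$$
\hat\varepsilon\le C\delta\varepsilon+O(\delta^\infty),\qquad\hat G\le C\delta G+C\lambda^{N+2}\varepsilon+O(\delta^\infty). \tag{5.3}
$$

**Proof.** Put
$$
X(z)=\int_{\{|v|<r\}}(|\nabla h|^2+g^2)\,dx_N .
$$
By (4.6) and (4.7), $\mathcal B_r+\int_{D_r}X\,dz\le C\varepsilon^2$.

Let $\eta(z)$ be a standard cutoff function, supported in $D_{r-\delta}$ and equal to $1$ on $D_{r-2\delta}$. Let $\kappa$ be a real Schwartz function whose Fourier transform is $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $S$ be convolution in $z$ with $\kappa_\lambda(z)=\lambda^N\kappa(\lambda z)$.

*Step 1. A pointwise bound.* We claim that
$$
\rho\le C\delta^5\quad\text{on }P_{r-\delta}. \tag{5.4}
$$
Put $\sigma=\delta^5$ and let $(z_0,y)\in P_{r-\delta}$. Consider a cube $K_{2\sigma}$ with centre $(z_0,x_N^0)$, where $-L\le x_N^0\le\Phi(z_0,y)-C_1\sigma$. If $C_1$ is large, then $x_N\le\Phi(z,y-2\sigma)-\sigma$ throughout the cube.

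At any point of the cube where $v>y-2\sigma$, we therefore have $\rho(z,y-2\sigma)\ge\sigma$. By Chebyshev's inequality, such points have measure at most $4\varepsilon^2/\sigma\le c\sigma^B$. Lemma 2.2 gives $v\le y-\sigma$ in $K_\sigma$.

Using countably many cubes and levels, and the monotonicity of $U_-$ in $y$, we obtain $U_-\ge\Phi-C\sigma$. The bound $U_+\le\Phi+C\sigma$ is symmetric.

*Step 2. The failure of a level set to be a graph is quadratic.* We claim that
$$
U_+-U_-\le C\delta^{-1}X\quad\text{on }P_{r-\delta}. \tag{5.5}
$$
If $|v|<r$ on $[U_-,U_+]$, then
$$
U_+-U_-=-\int_{U_-}^{U_+}h_N\,dx_N\le\sqrt{(U_+-U_-)X},
$$
and (5.5) follows. Otherwise $v$ has to decrease by at least $\delta$ while its values lie in $I_r$. Then (4.6) gives $\delta\le\int_{\{|v|<r\}}(v_N)_-\,dx_N\le CX$, and (5.5) follows from $U_+-U_-\le L$.

Next, by (4.6) and the version of (4.7) on a line, the set of integration in (4.4) has length at most $C(\phi(s_2)-\phi(s_1)+X)$. Hence
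$$
|\widetilde H(z,s_2)-\widetilde H(z,s_1)|\le C\Big(\sqrt{|\phi(s_2)-\phi(s_1)|\,X}+X\Big). \tag{5.6}
$$
In particular, $|\widetilde H(z,s)-H(z,\phi(s))|\le CX$.

*Step 3. High frequencies.* Fix $y\in I_{r-\delta}$ and put $f=\eta H(\cdot,y)$. We claim that
$$
\|f-Sf\|_{L^2}\le C\delta^2\varepsilon. \tag{5.7}
$$
We write $\mathcal R(b_1,b_2)$ for a sum of two functions, the first of $L^2$ norm at most $Cb_1$ and the second of $L^1$ norm at most $Cb_2$.

Put $a=\delta^4$, so that $\lambda=a^{-4-1/\gamma}$. Let $\chi$ be a standard cutoff function supported in $(y-a,y+a)$ and equal to $1$ on the middle half of this interval. Define two averages,
$$
H_1(z)=\frac{\int\chi H\,dy'}{\int\chi\,dy'},\qquad H_2(z)=\frac{\int\chi\widetilde H\,ds}{\int\chi\,ds},\qquad f_i=\eta H_i .
$$
The first denominator is at least $a$. By (1.4), the second is at least $ca^{1/\gamma}$. We have $\|H_i\|_{L^2(D_r)}\le\varepsilon$, and (5.6) gives $f-f_i=\mathcal R(\sqrt a\,\varepsilon,\varepsilon^2)$.

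The first average is regular in $x'$: by (4.2), $\|\nabla'f_1\|_{L^2}\le C\varepsilon/a$. The second is regular in $t$: by (4.3),
$$
\partial_tH_2=\operatorname{div}'E_1+E_2,\qquad|E_1|+|E_2|\le Ca^{-1-1/\gamma}(\sqrt X+X).
$$
Let $T$ be mollification in $x'$ at scale $a^2$. These bounds give
$$
f-Tf_2=(f-f_1)+(f_1-Tf_1)+T(f_1-f_2)=\mathcal R(\sqrt a\,\varepsilon,\varepsilon^2),
$$
$$
\nabla_zTf_2=a^{-3-1/\gamma}\,\mathcal R(\varepsilon,\varepsilon^2).
$$
The operator $1-S$ equals $\lambda^{-1}\nabla_z$ composed with convolution by a kernel of bounded $L^1$ norm. So $(1-S)Tf_2=\mathcal R(a\varepsilon,a\varepsilon^2)$, and therefore $f-Sf=\mathcal R(\delta^2\varepsilon,\varepsilon^2)$.

By (5.4), $|f-Sf|\le C\delta^5$. Thus
$$
\|f-Sf\|_{L^2}^2\le C\delta^2\varepsilon\|f-Sf\|_{L^2}+C\delta^5\varepsilon^2,
$$
which proves (5.7).

*Step 4. The correction.* The function $H$ may jump in $y$. We remove the jumps by putting
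$$
H^*(z,y)=H(z,y)-\int_{\{-r<v\le y\}}\frac{|\nabla h|^2}{|n|^2}\,dx_N .
$$
Then $\partial_yH^*=[F_3]$ by (4.4), and $|H^*-H|+|H^*-\widetilde H|\le CX$. Define
$$
\Psi=S(\eta H^*),\qquad\psi=S(\eta w)+\mathcal L\Psi .
$$
These functions satisfy (3.7) and have the required spectrum. By (4.5) and (4.2),
$$
\Psi_y=S(\eta[F_3])=-S\Big(\frac\eta Q\big(g+\Phi_y(w+\mathcal L\widetilde H)-2\nabla'\Phi\cdot\nabla'H\big)\Big).
$$
We use the last expression to define $\Psi_y$ for every $y$.

The functions $w$, $H$, $H^*$ and $\widetilde H$ have $L^1(D_r)$ norms at most $C\varepsilon$, uniformly in $y$ and $s$. Moving the $z$-derivatives onto the kernel and the coefficients, we get
$$
|\Psi|+|\nabla'\Psi|+|\psi|+|\Psi_y+S(\eta g/Q)|\le C\lambda^{N+2}\varepsilon. \tag{5.8}
$$
This proves (5.2).

We need three more relations. For $z\in D_{r-3\delta}$,
$$
|\nabla'\Psi+S(\eta[F_1])|+|\psi-S(\eta[F_2])|\le C\lambda^{N+2}\varepsilon^2+O(\delta^\infty), \tag{5.9}
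$$
$$
g=S(\eta g)+O(\delta^\infty). \tag{5.10}
$$

To prove (5.9), use (4.2). Replacing $H^*$ by $H$ or $\widetilde H$ costs at most $C\lambda^{N+2}\int X$. The remaining error consists of terms with a derivative on $\eta$. They are supported at distance at least $\delta$ from $D_{r-3\delta}$, and $\lambda\delta\ge1/\delta$. Since $\kappa$ is a Schwartz function, they contribute $O(\delta^\infty)$.

To prove (5.10), note that $g$ is a quadratic polynomial in $q$, $\Phi_y$ and $\nabla'\Phi$. It is therefore a finite sum of products $b_0b_1$. Here $b_0$ depends only on $(\Phi_0,q_0)$, while $b_1$ is bounded by $C\lambda^2$ and has spectrum in $\{|\xi|\le\lambda/2\}$. The function $\eta b_0$ differs by $O(\delta^\infty)$ from a function with spectrum in the same ball. Since $S$ is the identity on frequencies $|\xi|\le\lambda$, (5.10) follows.

*Step 5. The new defect.* Since $q=Q+g/\Phi_y$, the defect of the new pair is
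$$
\hat g=g+Q\Psi_y+\Phi_y\psi-2\nabla'\Phi\cdot\nabla'\Psi+\Big\{(g/\Phi_y+\psi)\Psi_y-|\nabla'\Psi|^2\Big\}.
$$
By (5.1) and (5.8), the expression in braces is bounded by $C\lambda^{-1}(|g|+\varepsilon)$. Since $Q$ is Lipschitz in $z$,
$$
|S(\eta g)-QS(\eta g/Q)|\le C\lambda^{-1}G .
$$
Together with (5.8) and (5.10), this proves the bound for $\hat G$ in (5.3), already on $P_{r-3\delta}$.

For the $L^2$ bound put $(c_1,c_2,c_3)=(2\nabla'\Phi,\Phi_y,Q)$. By (5.9), (5.10) and (4.5), on $P_{r-3\delta}$ we have
$$
\hat g=\sum_{i=1}^3\Big(c_i\cdot S(\eta[F_i])-S(\eta\,c_i\cdot[F_i])\Big)+g^\sharp,\qquad\|g^\sharp\|_{L^2}\le C\lambda^{-1}\varepsilon+O(\delta^\infty).
$$
Multiply by $\hat g$ and integrate over $P_{r-3\delta}$. The $i$-th commutator gives $\int_{W_r}\eta\,F_i\cdot\Xi_i$, where
$$
\Xi_i(z,y)=\int\kappa_\lambda(z_1-z)\big(c_i(z_1,y)-c_i(z,y)\big)\,(\hat g\mathbf 1_{P_{r-3\delta}})(z_1,y)\,dz_1 .
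$$
Write $\|\hat g\|$ for the norm in $L^2(P_{r-3\delta})$. The $c_i$ are Lipschitz in $z$ and $\hat g$ is bounded. Hence
$$
\|\Xi_i\|_{L^2(P_r)}\le C\lambda^{-1}\|\hat g\|,\qquad\sup|\Xi_i|\le C\lambda^{-1}.
$$
The bounds following (4.1), the Cauchy–Schwarz inequality and (4.7) now give
$$
\int_{W_r}|F_i||\Xi_i|\le C\varepsilon\Big(\int_{W_r}|\Xi_i|^2\Big)^{1/2}+C\varepsilon^2\sup|\Xi_i|\le C\lambda^{-1}\varepsilon\,(\|\hat g\|+\varepsilon).
$$
Therefore
$$
\|\hat g\|\le C\lambda^{-1/2}\varepsilon+O(\delta^\infty)\le C\delta^2\varepsilon+O(\delta^\infty). \tag{5.11}
$$

*Step 6. The new height.* We have $\hat\rho\le(U_+-U_-)+|H-\Psi|$. By (5.4) and (5.5), $(U_+-U_-)^2\le C\delta^4X$. Also $|\Psi-S(\eta H)|\le C\lambda^N\varepsilon^2$. With (5.7) this gives
$$
\sup_{y\in I_{r-3\delta}}\int_{D_{r-3\delta}}\hat\rho^{\,2}\,dz\le C\delta^4\varepsilon^2 .
$$
Furthermore, $\hat\rho+|\hat g|\le C\delta^5$ on $P_{r-3\delta}$, and $\mathcal B_{r-3\delta}\le C\varepsilon^2$. Apply Lemma 4.2 to the new pair on $P_{r-3\delta}$ and use (5.11). The result is
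$$
\int_{W_{r-4\delta}}|\nabla\hat h|^2\le C\delta^2\varepsilon^2+O(\delta^\infty).
$$
This completes the proof of (5.3). ∎

## 6. Completion of the proof of Theorem 1.1

**Lemma 6.1.** *Let $e$ be as in Section 3. Let $(\Phi_0,q_0)$ be admissible on $P_R$, and let it satisfy (3.8) with $L/2$ and $\Lambda/2$ in place of $L$ and $\Lambda$. There is $\varepsilon_1>0$ with the following property. If*
$$
\sup_{P_R}(\rho+|g|)\le\varepsilon_1
$$
*for this pair, then $U_-=U_+=\Phi$ on $P_{R/2}$, where $\Phi$ is a graph function with $\Phi_y\ge1/\Lambda$.*

*The number $\varepsilon_1$, and the bounds for the $z$-derivatives of $\Phi$ and $\Phi_y$, depend only on $N,\gamma,M,R,L,\Lambda$ and on bounds for the $z$-derivatives of $\Phi_0$, $\partial_y\Phi_0$ and $q_0$.*

**Proof.** Put $\delta_j=2^{-j}\delta_0$, $r_0=3R/4$ and $r_{j+1}=r_j-4\delta_j$. If $\delta_0\le R/32$, then $r_j\ge R/2$ for all $j$. The associated frequencies satisfy $\lambda_{j+1}\ge8\lambda_j$.

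We apply Lemma 5.1 repeatedly, obtaining pairs $(\Phi_j,q_j)$ on $P_{r_j}$ with quantities $\varepsilon^{(j)}$ and $G^{(j)}$. For small $\delta_0$ its hypotheses are preserved, for the following reasons.

- The condition on the spectrum holds because $2\lambda_j\le\lambda_{j+1}/4$.
- By (5.2) and Bernstein's inequality, the $z$-derivatives of order at most three of the $j$-th correction are bounded by $C\lambda_j^3\delta_j^A\le C\delta_j$. The total correction is therefore at most $C\delta_0$, and (3.8) persists.
- By (5.3), $\varepsilon^{(j+1)}\le C'\delta_j^{2A+1}\le\delta_{j+1}^{2A}$ and $G^{(j+1)}\le C'\delta_j^{A+1}\le\delta_{j+1}^A$.

Fix such a $\delta_0$. The energy bound after Lemma 2.1 gives $\mathcal B_R\le C$, so Lemma 4.2 gives $(\varepsilon^{(0)})^2\le C\varepsilon_1$. Hence (5.1) holds for $j=0$ if $\varepsilon_1$ is small.

For every $p$, the numbers $b_j=\varepsilon^{(j)}\delta_j^{-p}$ satisfy $b_{j+1}\le C2^p\delta_jb_j+C_p$, so they are bounded. Thus $\varepsilon^{(j)}=O(\delta_j^\infty)$. The second inequality in (5.3) then gives $G^{(j)}=O(\delta_j^\infty)$ in the same way.

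By (5.2) and Bernstein's inequality, $\Phi_j$ and $\partial_y\Phi_j$ converge uniformly on $P_{R/2}$ together with all $z$-derivatives. Let $\Phi$ be the limit. Since $\varepsilon^{(j)}\to0$, we have $U_\pm(z,y)=\Phi(z,y)$ for a.e. $z$ and all rational $y$. By monotonicity this holds for all $y$. ∎

**Proof of Theorem 1.1.** After translating the coordinates and adding a constant to the nonlinearities, we may assume that the given point of $P$ is the origin and that $\Phi(0,0)=0$. Choose $L$, and then $R$, so small that:

- the closure of $D_{4R}\times(-2L,2L)$ lies in the set where $\Phi$ represents $v$;
- $P_{4R}\subset P$, and $|\Phi|\le L/4$ on $P_{4R}$.

By Lemma 2.2, $v_i\to v$ uniformly on this closure. So for large $i$ the function $v_i$ satisfies (3.1), and its functions $U_\pm$ converge to $\Phi$ uniformly on $P_R$.

Lemma 3.1, applied with $2R$ in place of $R$, gives a function $q$ such that $(\Phi,q)$ has no defect on $P_{2R}$. We adapt this pair to $\phi_i$. Let $\beta_i$ correspond to $\phi_i$, put $s_0=\beta(0)$, and define
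$$
\Phi^i(z,y)=\Phi(z,0)+\int_0^y\frac{1+|\nabla'\Phi(z,y')|^2}{q(z,\beta_i(y'))}\,dy',
$$
$$
q^i(z,s)=q(z,s_0)+\int_{\phi_i(s_0)}^{\phi_i(s)}\Delta'\Phi^i\,dy-\int_{s_0}^s\Phi^i_t(z,\phi_i(\tau))\,d\tau .
$$

We have $\beta_i\to\beta$ outside a countable set. By dominated convergence, $\Phi^i\to\Phi$ uniformly on $P_R$ together with all $z$-derivatives. By (3.7), it follows that $q^i-q\to0$ uniformly on $D_R\times\phi_i^{-1}(I_R)$.

So for large $i$ the pairs $(\Phi^i,q^i)$ are admissible for $\phi_i$, with all bounds uniform in $i$. Their quantities $\rho$ and $g$ tend to zero uniformly. Lemma 6.1 gives graph functions $\Phi_i$ on $P_{R/2}$ that represent $v_i$, with uniform bounds. They converge to $\Phi$ uniformly, and by interpolation so do their $z$-derivatives. ∎

## 7. Proofs of Theorems 1.2, 1.3 and 1.4

### 7.1. Proof of Theorem 1.2

*A universal bound for $m>1$.* Let $\Omega\subset\{|x|<R_0\}$. For $t_0<t\le t_0+1$ put
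$$
\bar e=k+(t-t_0)^{-1/(m-1)}\big(C_0(2R_0^2-|x|^2)\big)^{1/m}.
$$
If $C_0$ is large, then $\bar e_t\ge\Delta\phi(\bar e)$ and $\phi(\bar e)\ge M$.

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Use Lemma 2.1 with $\zeta=\eta(t)\chi((y-\phi(\bar e))/\sigma)$, where $\eta\ge0$, and let $\sigma\to0$. Since $\phi$ is smooth with $\phi'>0$ on $(k,\infty)$, we get
$$
\frac d{dt}\int_\Omega(e-\bar e)_+\,dx\le\int_{\{e>\bar e\}}(\Delta\phi(\bar e)-\bar e_t)\,dx\le0 .
$$
As $\bar e\to\infty$ when $t\downarrow t_0$, it follows that $e\le\bar e$. The lower bound is symmetric. Thus $|e|\le C$ for $t\ge1$, independently of the solution. For $m\le1$ such a bound is part of the data. From now on, constants depend only on the quantities listed in the theorem.

*Approach to the harmonic function.* Put
$$
\mathcal H(t)=\int_\Omega\int_{\beta(V)}^e(\phi(s)-V)\,ds\,dx,\qquad\mathcal I(t)=\int_\Omega|\nabla(v-V)|^2\,dx .
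$$
For $t\ge1$, Poincaré's inequality gives $0\le\mathcal H\le C\|v-V\|_{L^1}\le C\sqrt{\mathcal I}$. Since $V$ is harmonic, Lemma 2.1 with $\zeta=\eta(t)(y-V)$ gives
$$
\mathcal H'=-\mathcal I-\int_\Omega(e-\beta(V))V_t\,dx\le-\mathcal I+C\varepsilon_*\le-c\mathcal H^2+C\varepsilon_* .
$$
Hence $\mathcal H(t)\le C(1/t+\sqrt{\varepsilon_*})$ for $t\ge2$ and $\varepsilon_*\le1$. Integrating the first inequality, we obtain
$$
\int_{t-1}^{t+1}\|v-V\|_{H^1(\Omega)}^2\,d\tau\le C\big(1/t+\sqrt{\varepsilon_*}\big),\qquad t\ge3. \tag{7.1}
$$

*Regularity.* Suppose that the first assertion is false. Then there are data $V_i$ with $|\partial_tV_i|\le1/i$, solutions $e_i$, and times $t_i\to\infty$, such that $e_i$ is not classical for $|t-t_i|<\frac12$. Shift $t_i$ to $0$.

Along a subsequence, $V_i$ converges uniformly for $|t|\le1$ to a harmonic function $V_\infty(x)$. This function satisfies (1.6), and $|V_\infty|\ge\nu$ on $\partial\Omega$. By (7.1), $v_i\to V_\infty$ in $L^2$. By Lemma 2.2, the convergence is locally uniform, and $|v_i|\ge\nu/2$ near $\partial\Omega$ for $|t|\le\frac34$.

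The function $\beta(V_\infty)$ is a stationary weak solution. By (1.6), it is regular at every point of the compact set $\{V_\infty=0\}\times[-\frac12,\frac12]$. By Theorem 1.1, for large $i$ the solution $e_i$ is regular in a fixed neighbourhood of this set. Outside that neighbourhood, $v_i$ is bounded away from zero.

Where $v_i\ne0$ the equation is locally uniformly parabolic with smooth coefficients, so $v_i$ is smooth there [18].

Near the interface, Lemma 3.1 gives
$$
\partial_y\Phi_i=\frac{|n|^2}{q(z,\beta(y))},
$$
with $q$ positive and continuous. The function $\beta$ is continuous for $y\ne0$, with $\beta(0-)=0$ and $\beta(0+)=k$. Hence $v_i$ is $C^1$ up to the interface from each side, and on the interface
$$
|\nabla v_i^+|=q(z,k)/|n|,\qquad|\nabla v_i^-|=q(z,0)/|n| .
$$
By (3.7), $q(z,k)-q(z,0)=-k\,\partial_t\Phi_i(z,0)$. Since $\mathcal V=-\partial_t\Phi_i/|n|$, this is the Stefan condition in (1.1). So $e_i$ is classical, which is a contradiction.

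If $V$ is steady, the same argument applies along every sequence $t_i\to\infty$. Theorem 1.1 then gives the convergence of the interface in $C^\infty$.

*The planar case.* We used (1.6) only to know that $V_\infty$ has no critical zero. In the doubly connected case, the maximum principle shows that $\{V_\infty>0\}$ and $\{V_\infty<0\}$ are both connected.

At a critical zero, at least four sectors of alternating sign would meet. Joining two positive sectors inside $\{V_\infty>0\}$ would give a Jordan curve in $\{V_\infty\ge0\}$ that separates two negative sectors. This is impossible. ∎

### 7.2. Proof of Theorem 1.3

The weak solution exists and is unique by monotonicity in $H^{-1}$ [4]. It is bounded by the maximum principle, and $v$ is continuous in the interior by [12]. Since $\phi(k-s)=-\phi(s)$, the function $k-e(x',-x_N,t)$ is a solution with the same data. So $v$ is odd in $x_N$ and vanishes on $\{x_N=0\}$.

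The harmonic extension of the boundary values is
$$
V=x_N\Big(|x'|^2-\frac{N-1}3x_N^2-\frac12\Big).
$$
The proof of (7.1) used neither (1.6) nor the lower bound in (1.5). So the time translates of $v$ converge to $V$ in $L^2$.

On the disc $\{x_N=0\}$ we have $V_{x_N}=|x'|^2-\frac12$. Apply Theorem 1.1 at the centre, with $x_N$ reversed, and on the sphere $\{|x'|=\frac9{10},\ x_N=0\}$. For all large $t$, it shows that $v(\cdot,t)$ is negative just above the centre and positive just above this sphere.

Fix such a $t$ and a closed radial segment from the centre to the sphere. Suppose that $\{v(\cdot,t)=0\}$ is a topological hypersurface near each point of the segment. This set contains the disc. By invariance of domain, it coincides with the disc near each such point.

The sign of $v(\cdot,t)$ just above the disc is then well defined and locally constant along the segment. But it differs at the two endpoints, which are regular points. This contradiction proves the theorem. ∎

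### 7.3. Proof of Theorem 1.4

Let $\mathcal N$ be the image under $\phi$ of the set where $\phi'$ vanishes or does not exist. It is a null set because $\phi$ is Lipschitz.

Let $y_0=v(x_0,t_0)\notin\mathcal N$. Then $\phi^{-1}(y_0)$ is a single point $s_0$, and $b=\phi'(s_0)>0$. Consequently $|e-s_0|\le C|v-y_0|$.

Let $\omega(r)$ be the supremum in the statement, defined for $r\le r_0$. Suppose that $\omega(r)r^{-\theta}$ is unbounded for some $\theta\in(1,2)$. Choose $r_i\to0$ such that this function attains its maximum over $[r_i,r_0]$ at $r_i$. Put $\omega_i=\omega(r_i)$, so that $\omega_i\to0$, and define
$$
e_i(x,t)=\frac{e(x_0+r_ix,\,t_0+r_i^2t)-s_0}{\omega_i},\qquad\phi_i(s)=\frac{\phi(s_0+\omega_is)-y_0}{\omega_i}.
$$
The $\phi_i$ are uniformly Lipschitz and converge locally uniformly to $bs$. For each $\ell\ge1$ and large $i$,
$$
|e_i|+|v_i|\le C\ell^\theta\qquad\text{for }|x|\le\ell,\ |t|\le\ell^2 .
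$$

The sequence $v_i$ is precompact in $L^2_{\rm loc}$. Indeed, $\nabla v_i$ is locally bounded in $L^2$, and $v_i-be_i\to0$ locally uniformly. Moreover, by the equation, any fixed spatial mollification of $e_i$ is locally Lipschitz in $(x,t)$, uniformly in $i$.

A limit $v_\infty$ solves $\partial_tv_\infty=b\Delta v_\infty$ in $\mathbb R^{N+1}$ and has growth of order $\theta<2$. By the interior estimates for the heat equation, it is an affine function of $x$ alone. By Lemma 2.2, the convergence is locally uniform. So $v_\infty(0,0)=0$, and the supremum of $|v_\infty|$ over the unit cylinder is $1$.

Thus $v_\infty=\xi\cdot x$ with $\xi\ne0$. Theorem 1.1 shows that the origin is regular for $e_i$ when $i$ is large. Hence $(x_0,t_0)$ is regular for $e$.

At every nonregular point, therefore, either $v\in\mathcal N$ or $v$ is differentiable in $x$ with zero gradient. Together with (2.1), this proves the last assertion. ∎
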